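\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CG}{\mathcal G}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CU}{\mathcal U}
\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}
\newcommand{\fkl}{\mathfrak l}
\newcommand{\fkp}{\mathfrak p}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\RU}{\mathrm U}
\newcommand{\hotimes}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spf}{Spf}

\newtheorem{theorem}{Theorem}[section]
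\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A $p$-adic Gross--Zagier formula for diagonal cycles]{A $p$-adic Gross--Zagier formula for arithmetic diagonal cycles at inert and ramified primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the $p$-adic logarithm of the Gan--Gross--Prasad cycle for $\RU(n-1)\times\RU(n)$ as the value of a $p$-adic $L$-function outside its range of interpolation. The formula holds in arbitrary dimension. The prime may be split or inert in the CM extension, and for odd $n$ it may be ramified, in which case we use the exotic smooth models. The proof rests on a Lubin--Tate coordinate transverse to the smaller Shimura variety.
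\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Gross--Zagier formula has two $p$-adic counterparts. The first, due to Perrin-Riou \cite{PR}, computes the $p$-adic height of a Heegner point. The second, due to Bertolini--Darmon--Prasanna \cite{BDP} and extended by Liu--Zhang--Zhang \cite{LZZ}, computes its $p$-adic logarithm. In higher dimension, Heegner points are replaced by the arithmetic diagonal cycles of Gan--Gross--Prasad \cite{GGP}, and the basic problem is to detect these cycles by $L$-functions.

Most work on this problem concerns heights, and follows the trace formula strategy of W.~Zhang \cite{Z12}. At inert places the strategy needs the arithmetic fundamental lemma, proved in \cite{Z21}. At ramified places it needs arithmetic transfer. This was first formulated by Rapoport--Smithling--Zhang \cite{RSZ1}, on moduli spaces that are smooth in spite of the ramification; see \cite{RSZ2,LRZ} for further cases and \cite{Qiu} for the archimedean place. Disegni--Zhang \cite{DZ} have proved an analog of Perrin-Riou's formula, under local hypotheses which include that $p$ is split and ordinary. Liu's anticyclotomic $p$-adic $L$-functions \cite{Liu} are also attached to split ordinary primes.

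In this paper we prove an analog of the second formula. The prime $p$ need not split, and no ordinarity is required on the larger unitary group. When $p$ ramifies, we use the exotic smooth models of \cite{RSZ1} at $p$ itself.

\smallskip

Let us state the result. Let $F/F_0$ be a CM extension with $F_0\neq\BQ$, and let $p$ be an odd prime. Let $v\mid p$ be a place with $F_{0,v}=\BQ_p$, and assume that the other $p$-adic places of $F_0$ split in $F$. The place $v$ may be split, inert, or ramified. Let $K$ be the completion of $F$ at a place over $v$, with uniformizer $\pi$ and residue field of order $q$. Let $n\geq 3$, with $n$ odd if $v$ ramifies. We consider unitary Shimura varieties
\[
   X\subset Y
\]
of signatures $(n-2,1)$ and $(n-1,1)$, whose level at $v$ is hyperspecial or exotic. Applying Hecke operators to the graph of the inclusion gives a cohomologically trivial cycle $\Delta$ on $X\times Y$. Its $p$-adic Abel--Jacobi image $\AJ_p(\Delta)$ is a linear form on $\Fil^{n-1}H_\dR^{2n-3}(X\times Y)$.

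Let $\omega$ be a holomorphic form of top degree on $Y$, belonging to a tempered representation $\Pi$. There is a natural Hecke operator $U$ at $v$, and we write $\CW$ for the finite-dimensional span of the forms $U^m\omega$. Each $\alpha\in\CW$ has Taylor coefficients along $X$,
\[
   a_j(\alpha),\qquad j=1,2,\dotsc,
\]
which are holomorphic automorphic forms on $\RU(n-1)$. We say that $a_j(\alpha)$ has \emph{weight} $j$, so that top forms on $X$ have weight $0$. The Petersson product of $a_j(\alpha)$ with an eigenform is a Gan--Gross--Prasad period. By the Ichino--Ikeda formula \cite{BCZ}, it is a square root of a central Rankin--Selberg $L$-value, up to the usual factors.

On the smaller group we take a Hida family, parametrized by a curve $\CU$, with $U$-eigenvalue $\beta_x$ at $x\in\CU$. A classical point $x$ of weight $j>0$ gives an eigenform $g_x$. We assume that the family has a tempered point $x_0$ of weight $0$. This point gives a class $\eta\in H^{n-2}_\dR(X)$. Finally, let $\Omega\in\BC_p^\times$ be the period of a Lubin--Tate group for $(K,\pi)$. Precise definitions are in \S\S\ref{s:ordinary}--\ref{s:results}.

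\begin{theorem}\label{intro thm}
For every $\alpha\in\CW$ there is a rigid analytic function $L_p(\alpha,\cdot)$ on $\CU$ with the following properties.

\smallskip\noindent\textup{(a)} At every classical point $x$, of weight $j>0$,
\[
   L_p(\alpha,x)=\frac{(j-1)!}{\Omega^j}\,
   \Bigl\langle a_j\Bigl(\Bigl(1-\frac{\pi^jU}{q\beta_x}\Bigr)\alpha\Bigr),\,g_x\Bigr\rangle .
\]
\textup{(b)} The operator $1-U/(q\beta_{x_0})$ is invertible on $\CW$, and
\[
   \AJ_p(\Delta)(\eta\otimes\omega)=\pm L_p\Bigl(\Bigl(1-\frac{U}{q\beta_{x_0}}\Bigr)^{-1}\omega,\ x_0\Bigr).
\]
\end{theorem}

The sign depends only on $n$ and on the conventions for $\AJ_p$. We also prove a version that does not require the choice of a family (Theorem \ref{main}). It shows that the logarithm of the cycle is a $p$-adic limit of classical periods (Corollary \ref{cor}). We know of no earlier formula of this kind for these cycles with $n\geq 3$ at an inert or ramified prime. At a split prime, $L_p$ is a function of the type constructed by Harris \cite{Ha}.

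\smallskip

Let us describe the proof. For $n=2$ and non-split $v$, the points of $X$ are supersingular, and the theory is quite different \cite{AI,Kr}. For $n\geq3$, however, $X$ meets the $\mu$-ordinary locus of $Y$. This locus carries a canonical lift $\Phi$ of Frobenius which preserves $X$. The key point is that $\Phi$ multiplies the conormal bundle of $X$ by exactly a uniformizer of $K$. It follows that, over the Igusa tower, $X$ has a canonical equation $t$ with
\[
   \Phi^*t=\pi t+t^q .
\]
We expand $\omega$ in $t$ and apply the ordinary projector of $X$ to the coefficients. The expansion needs a retraction onto $X$, but the projected series does not depend on it. An integral retraction shows that the series has bounded coefficients. The retraction coming from the complex ball, which need not be integral, shows that its invariant derivatives are the classical Taylor coefficients. The function $L_p$ is the Lubin--Tate Mellin transform of this series, and its value in weight $0$ is the restriction to $X$ of a $p$-adic primitive.

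Several ideas are taken from elsewhere. The computation of $\AJ_p$ by a primitive and an ordinary projector follows Darmon--Rotger \cite{DR}, and relies on Besser's theory \cite{Be2}. Interpolation on Lubin--Tate groups goes back to Coleman \cite{Co}, Katz \cite{Ka2}, and Schneider--Teitelbaum \cite{ST}; it was applied to Heegner points in \cite{LZZ}. For unramified $p$, the $\mu$-ordinary locus, its Hasse invariant, and its Hida theory are studied in \cite{Mo,GN,BR}. We reprove what we need, so as to include the ramified case.

Let us also say what is not proved. We obtain nothing about heights or complex derivatives, so the arithmetic Gan--Gross--Prasad conjecture itself is not addressed. We compute $\AJ_p(\Delta)$ only on classes $\eta\otimes\omega$ with $\omega$ holomorphic and $\eta$ ordinary, and we do not prove that the special value is non-zero.

\smallskip

The paper has three parts. Part 1 introduces the moduli spaces and the ordinary forms, and states the results. Part 2 expresses the Abel--Jacobi image by overconvergent primitives. Part 3 constructs the $p$-adic $L$-function and compares the two sides.

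\subsection*{Notation}
We fix an isomorphism $\BC\simeq\ov\BQ_p$ and an embedding $\tau_0\colon F\to\BC$. They determine a place $\fkp$ of $F$, which we assume lies over $v$. We put $K=F_\fkp$, with ring of integers $O$ and residue field $k$. We take $\pi=p$ if $v$ is unramified in $F$, and $\ov\pi=-\pi$ otherwise. Thus $q=\pi$ if $v$ splits, and $q/\pi^2$ is a unit if it does not. We put
\[
   d:=n-1 .
\]
We extend scalars from $K$ to $\ov\BQ_p$ or $\BC_p$ without changing notation. A number has \emph{Weil weight} $i$ if its complex absolute value is $q^{i/2}$. A \emph{Hecke operator} is a linear combination of spherical Hecke correspondences at good places prime to $p$. Differentials of complete rings are continuous differentials.

\part{The formula}

\section{The moduli spaces}

Let $W=W^\flat\oplus Fu$ be an $F/F_0$-hermitian space of dimension $n$, with $(u,u)=1$. We assume that $W^\flat$ has signature $(n-2,1)$ at the real place under $\tau_0$, and is positive definite at the other real places. We fix a lattice $\Lambda^\flat\subset W^\flat_v$, which we require to be self-dual if $v$ is unramified and $\pi$-modular if $v$ is ramified. The levels at $v$ are the stabilizers of $\Lambda^\flat$ and of $\Lambda:=\Lambda^\flat\oplus O_{F,v}u$. At the other $p$-adic places we take the stabilizers of self-dual lattices of the same shape.

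Choose a CM type $\Psi$ with $\tau_0\notin\Psi$ which, over each $p$-adic place $v'\neq v$, consists of the embeddings inducing one of the two places of $F$ over $v'$. We use the Shimura varieties of \cite[\S\S3--4]{RSZ3} for these data. By the choice of $\Psi$, the completion of their reflex field is $K$.

The variety for $W$ classifies pairs $(A_0,A)$ of abelian schemes with $O_F$-action, polarizations, and prime-to-$p$ level structure. Here $A_0$ has CM type $\Psi$. The type of $\Lie A$ is that of $\Lie A_0^n$, with one copy of $\ov\tau_0$ replaced by $\tau_0$. The polarizations are principal at $p$, except that for ramified $v$ the $p$-part of the kernel on $A$ is a subgroup of $A[\fkp]$ of order $q^{2\lfloor n/2\rfloor}$. Let $Y$ be the flat closure of the Shimura variety in this moduli space over $O$. Define $X$ in the same way from $W^\flat$. We take the prime-to-$p$ levels, on $A_0$ as well as on $A$, so small that $X$ and $Y$ are schemes and
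\[
   \iota\colon X\longrightarrow Y,\qquad (A_0,A^\flat)\longmapsto (A_0,A^\flat\times A_0)
\]
is a closed embedding.

Put $\CG:=A[\fkp^\infty]$. The factors of $A[p^\infty]$ at the places $v'\neq v$ are \'etale or multiplicative, so they do not contribute to deformations. We use the following known facts.

\begin{proposition}\label{models}
The schemes $X$ and $Y$ are smooth and projective over $O$, of relative dimensions $d-1$ and $d$. If $v$ ramifies, let $[\pi]$ denote the action of $\pi$ on $\Lie\CG$ through $O_F$. Then $\bigwedge^2([\pi]+\pi)=0$, and $[\pi]+\pi$ vanishes only at finitely many points of $Y_k$, none of which lies on $X$.
\end{proposition}

See \cite[\S4]{RSZ3}, and for the ramified local models \cite[\S3]{RSZ1}, \cite[\S7]{RSZ2}, and Richarz's result \cite[Prop.~4.16]{Ar}. We write $I$ for the ideal of $X$ in $Y$, and
\[
   L:=I/I^2
\]
for the conormal bundle.

\section{The $\mu$-ordinary locus}

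\subsection{The Hasse invariant}
Let $\fkl\subset\Lie\CG$ be the $\tau_0$-eigenline if $v$ is unramified, and the image of $[\pi]+\pi$ if $v$ is ramified. In the second case it is a line subbundle away from the finitely many points of Proposition \ref{models}, and we extend it to a line bundle on the regular scheme $Y$. On the special fiber, the operation $x\mapsto x^{[q]}$ on $\Lie\CG$ preserves $\fkl$. It therefore defines a section
\[
   h\in H^0\bigl(Y_k,\fkl^{-(q-1)}\bigr),
\]
which extends over the exceptional points because $d\geq 2$.

\begin{lemma}\label{hasse}
The bundle $\fkl^{-1}$ is ample. The section $h$ is non-zero at a point if and only if the multiplicative part $\CG^\mult$ is non-zero there, and then the Tate module of $\CG^{\mult}$ has rank one over $O$. The locus $h\neq0$ is affine, and is dense in $Y_k$ and in $X_k$.
\end{lemma}

\begin{proof}
On the generic fiber, the eigenspaces of $F$ on $H^1_\dR(A)$ are flat bundles. Using the polarization, we see that $\det\Lie A$ is numerically equivalent to $\fkl^{2}$. Numerical equivalence specializes, and $(\det\Lie A)^{-1}$ is ample. Hence $\fkl^{-1}$ is ample, and the locus $h\neq 0$ is affine.

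If $h\neq0$, then the $p$-operation is not nilpotent, so $\CG^\mult\neq0$. Conversely, suppose that the cocharacter group of $\CG^\mult$ has rank $r>0$ over $O$. On $\Lie\CG^\mult$, the number $r$ is the multiplicity of $\tau_0$ in the unramified case, and the rank of $[\pi]$ in the ramified case. Hence $r=1$ and $\fkl\subset\Lie\CG^\mult$, and so $h\neq 0$.

The locus $\CG^\mult\neq 0$ is the $\mu$-ordinary locus. It is dense by \cite[Th.~3]{KMS}, since the groups are quasi-split at $p$ and the special fibers are locally integral. Finally, $\CG^\mult=0$ at the exceptional points. The $p$-rank drops in pure codimension one \cite{Oo}, so $h$ also vanishes at these points.
\end{proof}

Choose an affine open $Y^\circ\subset Y$ with special fiber $\{h\neq0\}$, and put $X^\circ:=X\cap Y^\circ$. Let $B^\dagger\subset B$ be the weak completion and the $\pi$-adic completion of $\CO(Y^\circ)$. Put $R:=B/I$.

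\subsection{The canonical Frobenius}
Over $B$ the $p$-rank of $A$ is constant, so we have $p$-divisible subgroups $\CG^\mult\subset\CG^0\subset\CG$. Consider the finite flat subgroup
\[
   C:=A[q]^\mult+\CG^0[\pi]\subset A ,
\]
and define $C_0\subset A_0$ by the same formula. Let $\psi\colon A\to A/C$ and $\psi_0\colon A_0\to A_0/C_0$ be the quotient maps. We give the quotients the induced level structure, and the quasi-polarizations that pull back to $q$ times the given ones.

\begin{proposition}\label{frob}
The pair $(A_0/C_0,A/C)$ defines an endomorphism $\Phi$ of $\Spf B$ over $O$ which lifts the $q$-Frobenius. It is finite \'etale on the generic fiber, it preserves $B^\dagger$ and $I$, and it commutes with the prime-to-$p$ Hecke correspondences.
\end{proposition}

\begin{proof}
At a geometric point of characteristic zero, identify $\Lambda$ with $\Hom_{O_F}(T_vA_0,T_vA)$. The subgroup $\CG^\mult$ gives a primitive vector $x_+\in\Lambda$.

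If $v$ splits, then passing to the quotients replaces $\Lambda$ by $\delta\Lambda$, where $\delta=\mathrm{diag}(p^{-1},1,\dotsc,1)$ in a basis of $\Lambda_\fkp$ beginning with $x_+$. If $v$ does not split, then $x_+$ is isotropic and $\CG^0$ corresponds to $x_+^\perp$. We can write
\[
   \Lambda=Ox_+\oplus\Lambda_1\oplus Ox_-,
\]
with $x_-$ isotropic and $\Lambda_1$ orthogonal to $x_\pm$. (In the ramified case, the $u$-coordinate of $x_+$ is divisible by $\pi$. So $x_+$ spans a $\pi$-modular plane together with a vector of $\Lambda^\flat$, and this plane splits off.) The Tate module of $A_0[\fkp^\infty]$ is multiplied by $\pi^{-1}$. The three summands of the Tate module of $\CG$ are multiplied by $\pi^{-2}$, $\pi^{-1}$, and $1$. So $\Lambda$ is replaced by $\delta\Lambda$, where $\delta=\mathrm{diag}(\pi^{-1},1,\ov\pi)$.

In both cases $\delta\in\RU(W_v)$, and the lattices at the other places do not change. Thus over $B[1/p]$ we obtain a point of $Y$, related to the original one by an algebraic Hecke correspondence. Homomorphisms of abelian schemes extend over the normal ring $B$, so this point extends to a $B$-point of $Y$.

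Modulo $\pi$, the group $C$ is the kernel of the $q$-Frobenius. It is enough to check this at geometric points, and there it is clear on the \'etale and multiplicative parts. A local-local part occurs only if $v$ does not split. By the proof of Lemma \ref{hasse}, its Lie algebra has no $\tau_0$-component in the inert case, and is killed by $[\pi]$ in the ramified case. Its covariant Dieudonn\'e module $D$ therefore satisfies $V^2D=pD$, resp.\ $VD=\pi D$. So the kernel of the $q$-Frobenius on this part is the $\pi$-torsion, as required. The same argument applies to $C_0$. Hence we obtain a lift $\Phi$ of Frobenius.

On the generic fiber $\Phi$ is a branch of a finite \'etale algebraic correspondence. So it is \'etale there, and $\Phi^*b$ is algebraic over $\CO(Y^\circ)$ for $b\in\CO(Y^\circ)$. By Artin approximation for weakly complete algebras \cite{Bo}, $\Phi^*b\in B^\dagger$. On $X$ we have $C=C^\flat\times C_0$, so $\Phi$ preserves $X$. The last assertion is clear.
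\end{proof}

We denote by $U$ the trace of $\Phi$ on differential forms, both over $B[1/p]$ and over $R[1/p]$. It commutes with $d$ and with Hecke operators, and it preserves overconvergent forms \cite{MW}. On forms of top degree it is integral, and it reduces to the Cartier operator for the $q$-Frobenius. We have $U\Phi^*=q^d$ over $B$, and $U\Phi^*=q^{d-1}$ over $R$. For a form $\alpha$ of any degree over $B[1/p]$, put
\begin{equation}\label{depletion}
   \alpha^{[p]}:=\alpha-q^{-d}\Phi^*U\alpha ,\qquad\text{so that}\qquad U\alpha^{[p]}=0 .
\end{equation}

\subsection{Taylor coefficients}
Let $\widehat Y$ be the formal completion of $Y_K$ along $X_K$.

\begin{lemma}\label{tube}
There are a canonical retraction $\rho\colon\widehat Y\to X_K$ and a canonical isomorphism $\zeta\colon\rho^*L\simeq I$ lifting the identity of $L$. Over the $\mu$-ordinary locus, both commute with $\Phi$.
\end{lemma}

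\begin{proof}
Consider the flat bundle $\CV:=H^1_\dR(A)_{\tau_0}\otimes H^1_\dR(A_0)_{\tau_0}^{-1}$ on $Y_K$, and its Hodge line $\mathcal H\subset\CV$. The Kodaira--Spencer map $T_Y\to\Hom(\mathcal H,\CV/\mathcal H)$ is an isomorphism, and likewise for $X$. On $X_K$ there is a horizontal decomposition $\CV=\CV^\flat\oplus\CO$ with $\mathcal H\subset\CV^\flat$. It extends uniquely to a horizontal decomposition on $\widehat Y$.

The projection $\mathcal H\to\CO$ vanishes exactly to first order on $X_K$, so it identifies $\mathcal H$ with $I$. The projection $\mathcal H\to\CV^\flat$ is a deformation of the Hodge line of $X$. Since the Kodaira--Spencer map of $X$ is an isomorphism, this deformation is induced by a unique retraction $\rho$. We get $\rho^*L\simeq\mathcal H\simeq I$.

The isogenies $\psi$ and $\psi_0$ give a horizontal isomorphism $\Phi^*\CV\simeq\CV$. It respects $\mathcal H$ and the decomposition, and it is the identity on the summand $\CO$. This proves the last assertion.
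\end{proof}

Thus $\widehat Y$ is the completion of the normal bundle along its zero section. Decomposing a top form $\alpha$ into homogeneous parts along the fibers gives sections
\[
   a_j(\alpha)\quad\text{of}\quad\Omega_X^{d-1}\otimes L^j,\qquad j\geq1 .
\]
Over $\BC$, the retraction is the linear projection of the ball onto the smaller ball, and $(j-1)!\,a_j(\alpha)$ is the normal derivative of $\alpha$ of order $j-1$. In automorphic terms, one applies a root vector $j-1$ times and restricts to $\RU(W^\flat)$. So its Petersson product with a holomorphic form is a Gan--Gross--Prasad period, cf.~\cite{Ha}.

\begin{lemma}\label{multiplier}
Over $R$, the map $\Phi^*$ on $L$ equals $\pi\varphi$, where $\varphi$ is semilinear and takes generators to generators. There is an isomorphism $L\simeq\fkl^{-1}|_X$ under which $\varphi(s)\equiv c\,s^q/h \bmod \pi$ for all local sections $s$, with $c\in H^0(X_k,\CO)^\times$.
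\end{lemma}

\begin{proof}
The line bundle $H^1_\dR(A_0)_{\tau_0}$ comes from the finite \'etale moduli scheme of $A_0$, so it is trivial. By the proof of Lemma \ref{tube}, we get $L\simeq\fkl^{-1}$ on $X_K$. As $X$ is smooth and proper, this becomes an isomorphism over $X$ after scaling by a power of $\pi$ on each connected component. The scaling does not affect $\Phi^*$, because $\Phi$ preserves the components.

On $\CG^\mult$ we have $\psi=q\psi'$, where $\psi'$ is an isomorphism lifting the inverse of the $q$-Verschiebung. The Verschiebung induces $x\mapsto x^{[q]}$ on Lie algebras, and $\fkl\subset\Lie\CG^\mult$. So $\psi^*$ acts on $\fkl^{-1}$ as $q$ times a lift of $s\mapsto s^q/h$.

If $v$ splits, then $\psi_0$ is an isomorphism on $A_0[\fkp^\infty]$, and $q=\pi$. Otherwise $\psi_0$ has kernel $A_0[\fkp]$ there. It then acts on $H^1_\dR(A_0)_{\tau_0}$ by $\pi$ times a unit, and $q/\pi$ is $\pi$ times a unit. In both cases the lemma follows.
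\end{proof}

\subsection{The operator $U$ on automorphic forms}

\begin{definition}\label{tempered}
A form $\omega\in H^0(Y_K,\Omega^d)$ is \emph{tempered} if it belongs to an automorphic representation $\Pi$ of $\RU(W)$ with $\Pi_v$ tempered, and if there is a Hecke operator $T$ with $T\omega=\omega$ which kills $H^i_\dR(Y_K)$ for all $i\neq d$.
\end{definition}

From now on we fix such $\omega$ and $T$. Let $\CW\subset\Omega^d_{B^\dagger}[1/p]$ be the span of the forms $U^m\omega$, $m\geq0$. Note that $T$ is the identity on $\CW$.

\begin{lemma}\label{finite}
The space $\CW$ is finite-dimensional, and consists of restrictions of classical forms in $\Pi$ of some fixed level at $v$. Every eigenvalue $\gamma$ of $U$ on $\CW$ has complex absolute value at most $q^{d/2}$.
\end{lemma}

\begin{proof}
Let $P=MN\subset\RU(W_v)$ be the stabilizer of the line through $x_+$, with $\delta$ central in $M$. Let $P_0=M_0N_0$ be the stabilizer of $\Lambda$ in $P$. In the Shimura variety of infinite level at $v$, let $Z$ be the set of $\BC_p$-points with $\mu$-ordinary reduction at which $\CG^\mult$ corresponds to the line through $x_+$. Then $Z$ is stable under $P$, and $Z/P_0$ is the set of $\BC_p$-points of the generic fiber of $\Spf B$. So $P_0$-fixed forms in $\Pi$ restrict to forms over $B[1/p]$.

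Up to a translation of $A_0$, which acts trivially on $\Pi$, the map $\Phi$ is the bijection $Z/P_0\to Z/\delta^{-1}P_0\delta$ given by $\delta$, followed by the projection to $Z/P_0$. Hence $[N_0:\delta^{-1}N_0\delta]=q^d$, and $U$ is induced by the operator
\[
   \sum_{\nu\in N_0/\delta^{-1}N_0\delta}\Pi_v(\nu\delta^{-1})
\]
on $\Pi_v^{P_0}$. By \cite[\S4.1]{Cas}, this operator is locally finite, and its non-zero eigenvalues are eigenvalues of $q^d\delta^{-1}$ on the unnormalized Jacquet module. Since $\Pi_v$ is tempered, the eigenvalues of $\delta^{-1}$ there have absolute value at most $q^{-d/2}$.
\end{proof}

\section{Ordinary forms}\label{s:ordinary}

\subsection{The ordinary projector}
The generators $s$ of $L$ with $\varphi(s)=s$ form a pro-\'etale $O^\times$-torsor over $R$, the Igusa tower, cf.~\cite[Prop.~4.1.1]{Ka1}. Let $\wt R$ be the $\pi$-adic completion of its coordinate ring, and let $s$ be the universal generator. The lift $\Phi$ extends uniquely to $\wt R$. Put
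\[
   M:=\Omega^{d-1}_{\wt R},\qquad M_j:=\Omega^{d-1}_R\otimes L^j .
\]
Using $s$, we identify $M_j$ with the eigenspace in $M$ for the character $x\mapsto x^j$ of $O^\times$. The operator $U$ and the Hecke operators of $X$ act on $M[1/p]$ and commute with $O^\times$.

\begin{lemma}\label{projector}
The limit $e:=\lim U^{m!}$ exists pointwise on $M$, and $U$ is an automorphism of $eM$. The projector $e$ kills exact forms, and
\begin{equation}\label{ePhi}
   e\Phi^*=q^{d-1}U^{-1}e .
\end{equation}
\end{lemma}

\begin{proof}
The Cartier operator on the top forms of a smooth affine $k$-variety is locally finite, since it does not increase the order of poles along the boundary of a normal compactification. By d\'evissage, $U$ is locally finite on each $M/\pi^r$. This gives the first two assertions, and \eqref{ePhi} follows from $U\Phi^*=q^{d-1}$.

Let $\beta$ be an integral $(d-2)$-form and $\gamma$ an integral $1$-form. Then $U\beta\wedge\gamma=U(\beta\wedge\Phi^*\gamma)$, and $\Phi^*\gamma$ is divisible by $\pi$. So $U\beta$ is divisible by $\pi$, and $U^md\beta=dU^m\beta$ tends to $0$.
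\end{proof}

\begin{proposition}\label{control}
The module $\mathbf M:=\Hom_O(eM,O)$ is finite projective over $O[[O^\times]]$, and its fiber at $x\mapsto x^j$ is dual to $eM_j$. For $j\gg0$, the map $e\colon H^0(X,\Omega^{d-1}\otimes L^j)\to eM_j$ is surjective.
\end{proposition}

\begin{proof}
By Lemma \ref{multiplier}, $U$ acts on $M_j/\pi$ as multiplication by $(h/c)^j$, followed by the Cartier operator $\Omega^{d-1}\otimes L^{qj}\to\Omega^{d-1}\otimes L^j$. So it takes a form with denominator $h^m$ to a form with denominator $h^{m'}$, where $m'=\max(0,\lceil(m-j)/q\rceil)$. If $j\geq1$ and $m\geq 1$, then $m'<m$. Hence for $j\geq 1$,
\[
   eM_j/\pi\subset H^0(X_k,\Omega^{d-1}\otimes L^j).
\]
As $L$ is ample, these sections lift to $X$ for $j\gg0$. The last assertion follows from Nakayama's lemma.

Since $X^\circ$ is affine and the tower is \'etale, $M/\pi$ is an injective smooth representation of $O^\times$ over $k$. So is its summand $eM/\pi$. The invariants of $eM/\pi$ under $1+\pi O$ are $\bigoplus_{j=1}^{q-1}eM_j/\pi$, which is finite. Since $eM$ is $O$-flat, the first assertion follows by duality.
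\end{proof}

In particular $eM_0$ has finite rank. Since $e$ kills exact forms, it induces a map
\[
   \varepsilon\colon H^{d-1}_\dR(X_K)\longrightarrow H^{d-1}_\rig(X_k^\circ)\longrightarrow eM_0[1/p].
\]
We use the same letter for the second arrow. Let $\Fr$ denote the $q$-Frobenius on cohomology, and also the operator $q^{d-1}U^{-1}$ on $eM_0[1/p]$. Then $\varepsilon$ commutes with $\Fr$ by \eqref{ePhi}. Let $N_0\subset eM_0[1/p]$ from now on denote the sum of the generalized eigenspaces of $\Fr$ of Weil weight $d-1$, and let $e_0$ be $e$ followed by the projector onto $N_0$. Then $\varepsilon$ maps $H^{d-1}_\dR(X_K)$ into $N_0$. By Lemma \ref{hasse}, $\varepsilon$ is non-zero on every integral top form whose reduction is not killed by a power of the Cartier operator.

\subsection{Hida families}
Fix a large integer $r$, and let $\CD$ be the closed disc $|j|\leq|p^r|$. For $j\in\CD$ and $x\in O^\times$, put $x^j:=\exp(j\log x)$. We call $j$ \emph{classical} if it is a positive integer divisible by $(q-1)p^r$; then $x^j$ has its usual meaning.

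\begin{definition}
A \emph{Hida family} consists of a connected normal curve $\CU$, finite and surjective over $\CD$, and a nowhere vanishing section $\ell\in\mathbf M\otimes_{O[[O^\times]]}\CO(\CU)$ which is an eigenvector of $U$ and of the Hecke operators. We write $\beta_x$ for the eigenvalue of $U$ at $x$.
\end{definition}

Every system of eigenvalues on $eM_0[1/p]$ occurs in a Hida family, for large $r$. Indeed, by Proposition \ref{control} we may take for $\CU$ a branch of the normalized Hecke algebra, and scale a generic eigenvector so that it does not vanish at the given point.

Let $x\in\CU$ have classical weight $j$. Then $\ell_x\circ e$ is a Hecke eigenfunctional on the classical forms of weight $j$, of the level induced on $X$ by Lemma \ref{finite}. It is therefore the Petersson product with an eigenform $g_x$:
\begin{equation}\label{gx}
   \ell_x(e\,a)=\langle a,g_x\rangle .
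\end{equation}
By Proposition \ref{control}, $g_x\neq0$ when $j\gg 0$.

\section{Statement of the main results}\label{s:results}

Let $S$ be a Hecke operator on $X$ which kills $H^i_\dR(X_K)$ for $i\neq d-1$. Let $\Delta$ be the cycle on $X\times Y$ which, as a correspondence, is $S\circ\iota^*\circ T$. It has dimension $d-1$ and is cohomologically trivial. The Bloch--Kato logarithm of its \'etale Abel--Jacobi class is a linear form $\AJ_p(\Delta)$ on $\Fil^dH_\dR^{2d-1}(X_K\times Y_K)$. We define $\log_\omega\Delta\in H^{d-1}_\dR(X_K)$ by
\[
   (\log_\omega\Delta,\eta)=\AJ_p(\Delta)(\eta\otimes\omega)\quad\text{for all}\quad\eta\in H^{d-1}_\dR(X_K),
\]
where $(\ ,\ )$ is the Poincar\'e pairing. The period $\Omega$ is defined in \S\ref{s:mellin}.

\begin{theorem}\label{main}
\textup{(a)} For every $\alpha\in\CW$ there is a unique analytic function $\CL_\alpha\colon\CD\to eM\hotimes\BC_p$ such that, for all classical $j$,
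\[
   \CL_\alpha(j)=\frac{(j-1)!}{\Omega^j}\Bigl(e\,a_j(\alpha)-\frac{\pi^j}{q}\,U^{-1}e\,a_j(U\alpha)\Bigr).
\]
For every $j\in\CD$, the form $\CL_\alpha(j)$ has weight $j$.

\smallskip\noindent\textup{(b)} There is a unique linear map $\lambda\colon\CW\to N_0$ such that, for all $\alpha\in\CW$,
\[
   e_0\CL_\alpha(0)=\lambda(\alpha)-\frac1q\,U^{-1}\lambda(U\alpha).
\]
It satisfies $S\lambda(\omega)=\pm\,\varepsilon(\log_\omega\Delta)$.
\end{theorem}

We call a point $x_0$ of weight $0$ in a Hida family \emph{tempered} if $\ell_{x_0}\circ\varepsilon$ is non-zero on $H^{d-1}_\dR(X_K)$, and if $S$ can be chosen with $\ell_{x_0}\circ S=\ell_{x_0}$. In Theorem \ref{intro thm} we use such an $S$, and the class $\eta$ is defined by $(\,\cdot\,,\eta)=\ell_{x_0}\circ\varepsilon$.

\begin{corollary}\label{cor}
\textup{(i)} Let $j$ run through classical weights tending to $0$ in $\CD$. Then for all $\alpha\in\CW$,
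\[
   \CL_\alpha(0)=\lim\,(j-1)!\,\Omega^{-j}e\,a_j(\alpha).
\]
\textup{(ii)} Suppose that one side of the identity in Theorem \ref{intro thm}\textup{(b)} is non-zero. Then $\Delta$ is non-zero in the Chow group, and its class in the Bloch--Kato Selmer group is non-zero at $\fkp$. Moreover, for all but finitely many classical $x\in\CU$, the Gan--Gross--Prasad period of $g_x$ against some vector of $\Pi$ is non-zero.
\end{corollary}

\begin{remark}
When the representations are generic, the last assertion gives the non-vanishing of the central Rankin--Selberg values, by \cite{BCZ}. The non-vanishing of the Selmer class of $\Delta$ is the main hypothesis of the rank one theorem of \cite{LTXZZ}.
\end{remark}

\part{Geometric side}

\section{The Abel--Jacobi image}

\subsection{Inputs from $p$-adic cohomology}
The rigid cohomology of $Y_k^\circ$ is the de Rham cohomology of $B^\dagger[1/p]$. It is finite-dimensional, and $\Fr=\Phi^*$ is bijective on it. Hence so is $U=q^d\Fr^{-1}$.

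By \cite{Ch}, the eigenvalues of $\Fr$ on the degree $i$ rigid cohomology of a smooth variety, with supports in any closed subset, have Weil weight at least $i$. By the excision sequence, the part of $H^{d-1}_\rig(Y_k^\circ)$ of Weil weight $d-1$ comes from $H^{d-1}_\dR(Y_K)$, which is killed by $T$. Thus
\begin{equation}\label{weights}
   H^d_\rig(Y_k^\circ)\quad\text{and}\quad TH^{d-1}_\rig(Y_k^\circ)\quad\text{have Weil weights}\geq d .
\end{equation}

Next we recall Besser's finite polynomial cohomology \cite[Ths.~1.1, 1.2, and \S2]{Be2}. For $Z$ smooth and projective over $O$, there are exact sequences
\[
   0\longrightarrow H^{i-1}_\dR(Z_K)/\Fil^m\longrightarrow H^i_{\mathrm{fp}}(Z,m)\longrightarrow\Fil^mH^i_\dR(Z_K)\longrightarrow0,
\]
compatible with pullback and cup product. The value of $\AJ_p$ on a de Rham class is obtained by lifting the class to $H_{\mathrm{fp}}$ and summing its traces over the smooth components of the cycle. For the agreement with the \'etale definition, see \cite[\S9]{Be1} and \cite[Th.~B]{NN}.

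The groups $H_{\mathrm{fp}}$ are defined by cones of polynomials in $\Fr$. In our case this means the following. A lift $\wt\omega\in H^d_{\mathrm{fp}}(Y,d)$ of $\omega$ is represented on $Y^\circ$ by a pair $(\omega,G)$, where
\[
   G\in\Omega^{d-1}_{B^\dagger}[1/p],\qquad dG=P(\Phi^*)\omega,
\]
and $P$ is a polynomial whose roots have Weil weight $d$. Let $\iota'\colon Z\to Y$ be a morphism with $Z$ of relative dimension $d-1$, and suppose that $\Phi$ lifts compatibly to $Z$ over $Y^\circ$. Then $\iota'^*\wt\omega$ lies in $H^d_{\mathrm{fp}}(Z,d)=H^{d-1}_\dR(Z_K)$, and $P(\Fr)\iota'^*\wt\omega$ restricts to the class of $\iota'^*G$.

\subsection{The map $\lambda$}

\begin{proposition}\label{lambda}
There is a linear map $\lambda\colon\Omega^d_{B^\dagger}[1/p]\to N_0$ such that
\[
   \textup{(i)}\ \ \lambda(\Phi^*\alpha)=\Fr\lambda(\alpha),\qquad
   \textup{(ii)}\ \ \lambda(dG)=e_0\,\iota^*TG,\qquad
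   \textup{(iii)}\ \ S\lambda(\omega)=\pm\,\varepsilon(\log_\omega\Delta).
\]
\end{proposition}

\begin{proof}
Given $\alpha$, use \eqref{weights} to choose a polynomial $P$ with roots of Weil weight at least $d$, and an overconvergent form $G$, such that $P(\Phi^*)\alpha=dG$. The operator $P(\Fr)$ is invertible on $N_0$, and we put
\[
   \lambda(\alpha):=P(\Fr)^{-1}e_0\,\iota^*TG .
\]
If $G'$ is closed, then the class of $\iota^*TG'$ has Weil weights at least $d$ by \eqref{weights}, so $e_0\iota^*TG'=0$. Hence $\lambda(\alpha)$ does not depend on $G$. It does not change if $(P,G)$ is replaced by $(P'P,P'(\Phi^*)G)$, so it does not depend on $P$ either. Linearity and properties (i) and (ii) are now clear.

For (iii), write $\Delta=\sum c_a(p_a,\iota_a)_*[Z_a]$. Here each $p_a\colon Z_a\to X$ is a finite \'etale cover given by prime-to-$p$ level structure, and $\sum c_a\,p_{a*}\iota_a^*=S\iota^*T$. After pulling back to a deeper prime-to-$p$ level, we may assume that the $Z_a$ are embedded. The cup product of $\wt\omega$ with a lift of $\eta$ is a lift of $\pm\eta\otimes\omega$. So Besser's formula gives
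\[
   \AJ_p(\Delta)(\eta\otimes\omega)=\pm\sum_ac_a\,(\iota_a^*\wt\omega,\,p_a^*\eta),
   \qquad\text{that is,}\qquad
   \log_\omega\Delta=\pm\sum_ac_a\,p_{a*}\iota_a^*\wt\omega .
\]
All the maps involved commute with $\Phi$. Therefore $P(\Fr)\log_\omega\Delta$ restricts on $X_k^\circ$ to the class of $\pm S\iota^*TG$, where $(\omega,G)$ represents $\wt\omega$. Now apply $e_0$, and note that $\varepsilon(\log_\omega\Delta)$ lies in $N_0$.
\end{proof}

\part{Analytic side}

\section{Expansion in a Lubin--Tate coordinate}

Put $f(t):=\pi t+t^q$. Let $\mathcal F$ be the corresponding Lubin--Tate group over $O$, and let $z=\log_{\mathcal F}(t)$. Then $z\circ f=\pi z$, and $dz$ generates $O[[t]]\,dt$.

\subsection{The coordinate}
The Igusa tower lifts uniquely to the $(\pi,I)$-adic completion of $B$. Let $\wt B$ be the completed coordinate ring of this lift, so that $\wt B/I=\wt R$. The map $\Phi$ extends to $\wt B$. The extension is the base change of $\Phi$ on $B$, so the traces are compatible.

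\begin{lemma}\label{coordinate}
There is an element $t\in I\wt B$ with $t\equiv s\bmod I^2$ and $\Phi^*t=f(t)$.
\end{lemma}

\begin{proof}
We follow the approximation argument of Lubin and Tate. By Lemma \ref{multiplier}, any lift $t_1$ of $s$ satisfies the equation modulo $I^2$. Suppose that $E:=\Phi^*t_m-f(t_m)$ lies in $I^{m+1}$. Both terms are congruent to $t_m^q$ modulo $\pi$, and $\wt B/I^{m+1}$ is $O$-flat. So $E\equiv\pi E_0s^{m+1}\bmod I^{m+2}$ with $E_0\in\wt R$. Adding $b\,t_m^{m+1}$ to $t_m$ changes $E_0$ by $\pi^m\Phi^*b-b$. Since $1-\pi^m\Phi^*$ is invertible on $\wt R$, we can make $E_0$ vanish. Now pass to the limit.
\end{proof}

By formal smoothness, we may choose a section $\wt R\to\wt B$ of the projection. It identifies $\wt B$ with $\wt R[[t]]$. Every $\alpha\in\Omega^d_{\wt B}[1/p]$ is then of the form $\sum t^m\,dt\wedge\alpha_m$, with $\alpha_m\in M[1/p]$ bounded. We define
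\[
   \CC(\alpha):=\sum_{m\geq 0}e(\alpha_m)\,t^m\,dt\ \in\ (eM)[[t]][1/p]\,dt .
\]

The following lemma allows us to change the section, even to one that is not integral. Put $K_m:=K[t]/t^m$.

\begin{lemma}\label{homotopy}
Let $\theta$ be a continuous $K_m$-algebra automorphism of $\wt R\otimes K_m$ which is the identity modulo $t$. Then $e\circ\theta^*=e$ on $M\otimes K_m$.
\end{lemma}

\begin{proof}
We have $\theta=\exp(\xi)$ for a nilpotent continuous derivation $\xi$. On relative forms of top degree, the Lie derivative along $\xi$ is $d\circ i_\xi$. So $\theta^*-1$ takes values in exact forms, and $e$ kills these by Lemma \ref{projector}.
\end{proof}

\subsection{Properties of the expansion}

\begin{proposition}\label{taylor}
For $\alpha\in\Omega^d_B[1/p]$, we have the identity of formal power series
\[
   \CC(\alpha)=\sum_{j\geq1}e\,a_j(\alpha)\,z^{j-1}dz .
\]
Moreover, $e\,a_j(\Phi^*\alpha)=\pi^jq^{d-1}U^{-1}e\,a_j(\alpha)$.
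\end{proposition}

\begin{proof}
We work in $(\wt B/I^m)[1/p]$ for arbitrary $m$. The retraction $\rho$ of Lemma \ref{tube} maps $R$ into $\wt R[p^{-N}t]/t^m$ for some $N$. This ring is a $\pi$-adically complete nilpotent thickening of $\wt R$. So $\rho^*$ extends uniquely to $\wt R$, and the extension commutes with $\Phi^*$.

Put $z':=\zeta(\rho^*s)$. Both $z$ and $z'$ are congruent to $s$ modulo $I^2$, and both are multiplied by $\pi$ under $\Phi^*$. Suppose that $z-z'$ has leading term $bs^i$ with $i\geq2$. Then $\pi^i\Phi^*b=\pi b$, which forces $b=0$. Hence $z=z'$, and the definition of the $a_j$ reads
\[
   \alpha=\sum_{j\geq1}z^{j-1}dz\wedge\rho^*a_j(\alpha).
\]
The section $\rho^*$ and the integral section give two identifications of our ring with $\wt R\otimes K_m$. They differ by an automorphism as in Lemma \ref{homotopy}. This proves the first assertion. The displayed formula also gives $a_j(\Phi^*\alpha)=\pi^j\Phi^*a_j(\alpha)$ in $M[1/p]$, and the second assertion follows from \eqref{ePhi}.
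\end{proof}

We say that a power series $g$ with bounded coefficients has \emph{trace zero} if
\[
   \sum_{a\in\mathcal F[\pi]}g(t+_{\mathcal F}a)=0 .
\]
Equivalently, $g\,dz$ is killed by the trace $U_f$ of the map $t\mapsto f(t)$.

\begin{proposition}\label{trace}
For $\alpha\in\Omega^d_{\wt B}[1/p]$ we have $\CC(U\alpha)=(U\otimes U_f)\,\CC(\alpha)$. In particular, if $U\alpha=0$, then $\CC(\alpha)/dz$ has trace zero.
\end{proposition}

\begin{proof}
Factor the ring endomorphism $\Phi^*$ of $\wt R[[t]]$ as $\Phi_1\circ\Phi_2$. Here $\Phi_2$ is $\wt R$-linear and sends $t$ to $f(t)$, while $\Phi_1$ is $O[[t]]$-linear and agrees with $\Phi^*$ on $\wt R$. Both are finite locally free. After inverting $p$, the maps $\Phi^*$ and $\Phi_2$ are \'etale, and hence so is $\Phi_1$. Thus $U=U_2\circ U_1$, where $U_i$ is the trace of $\Phi_i$.

The operator $U_2=1\otimes U_f$ commutes with $e$, by continuity. The map $\Phi_1$ agrees modulo $t$ with the endomorphism $\Phi^*\otimes1$ of $\wt R\otimes K_m$, which is finite \'etale. So on this ring $\Phi_1=\theta\circ(\Phi^*\otimes1)$, with $\theta$ as in Lemma \ref{homotopy}. It follows that $eU_1=(U\otimes1)e$ modulo $t^m$, for every $m$. This proves the formula. The last assertion follows because $U$ is invertible on $eM$.
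\end{proof}

\section{The $p$-adic $L$-function}\label{s:mellin}

We recall the Fourier theory of Schneider--Teitelbaum \cite[Cor.~3.7, Lem.~4.6]{ST}. There is a period $\Omega\in\BC_p^\times$ such that the formula
\[
   g(t)=\int_O\exp(\Omega xz)\,d\mu_g(x)
\]
defines a topological isomorphism $g\mapsto\mu_g$, from the analytic functions on the open unit disc over $\BC_p$ to the locally $K$-analytic distributions on $O$. Under it, $d/dz$ corresponds to multiplication by $\Omega x$. The distribution $\mu_g$ is supported on $O^\times$ if and only if $g$ has trace zero.

Define the Mellin transform
\[
   \mathcal M(g,j):=\Omega^{-1}\int_{O^\times}x^{j}x^{-1}\,d\mu_g(x),\qquad j\in\CD .
\]
It is analytic in $j$, and $\mathcal M(t^m,\cdot)$ tends to $0$ uniformly on $\CD$ as $m\to\infty$. So it extends, coefficient by coefficient, to bounded series with coefficients in $eM\hotimes\BC_p$. If $g=\sum_{j\geq1} b_jz^{j-1}$ has trace zero, then the facts above give
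\begin{equation}\label{mellin}
   \mathcal M(g,j)=(j-1)!\,\Omega^{-j}b_j\quad\text{for classical $j$},
   \qquad\text{and}\qquad
   \mathcal M(dg/dz,0)=g(0).
\end{equation}

\begin{definition}
For $\alpha\in\Omega^d_B[1/p]$, put $\CL_\alpha(j):=\mathcal M\bigl(\CC(\alpha^{[p]})/dz,\ j\bigr)$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{main}\textup{(a)}]
By \eqref{depletion} and Proposition \ref{trace}, the series $\CC(\alpha^{[p]})/dz$ has trace zero. By \eqref{mellin} and Proposition \ref{taylor}, for classical $j$ we get
\[
   \CL_\alpha(j)=(j-1)!\,\Omega^{-j}e\,a_j(\alpha^{[p]}),
   \qquad
   e\,a_j(\alpha^{[p]})=e\,a_j(\alpha)-\pi^jq^{-1}U^{-1}e\,a_j(U\alpha).
\]
This is the asserted formula. The classical weights are Zariski dense in $\CD$. This gives uniqueness, and shows that $\CL_\alpha(j)$ has weight $j$ for all $j$.
\end{proof}

The next lemma computes the value in weight $0$.

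\begin{lemma}\label{value}
Let $\alpha\in\Omega^d_B[1/p]$. Suppose that $\alpha^{[p]}=dG$, where $G\in\Omega^{d-1}_B[1/p]$ and $UG=0$. Then $\CL_\alpha(0)=e\,\iota^*G$.
\end{lemma}

\begin{proof}
Over $\wt R[[t]]$, write $G=\sum t^mG_m+dt\wedge\sum t^mG'_m$, where $G_m$ and $G_m'$ are forms over $\wt R[1/p]$. Put $g:=\sum e(G_m)t^m$, so that $g(0)=e\,\iota^*G$. Since $e$ kills the forms $dG_m'$, we have
\[
   \CC(dG)=\frac{dg}{dz}\,dz .
\]
We also have $\CC(dz\wedge G)=g\,dz$. As $dz=\pi^{-1}\Phi^*dz$, the projection formula gives
\[
   U(dz\wedge G)=\pi^{-1}dz\wedge UG=0 .
\]
So $g$ has trace zero by Proposition \ref{trace}, and the lemma follows from \eqref{mellin}.
\end{proof}

\section{Comparison}

\begin{proof}[Proof of Theorem \ref{main}\textup{(b)}]
We first prove uniqueness. The eigenvalues $\beta$ of $U$ on $N_0$ have complex absolute value $q^{(d-1)/2}$. By Lemma \ref{finite}, the eigenvalues $\gamma$ of $U$ on $\CW$ therefore satisfy
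\begin{equation}\label{bound}
   |\gamma/(q\beta)|\leq q^{-1/2}<1 .
\end{equation}
So the operator $\lambda\mapsto\lambda-q^{-1}U^{-1}\lambda U$ is invertible on $\Hom(\CW,N_0)$.

Now let $\lambda$ be the map of Proposition \ref{lambda}, and let $\alpha\in\CW$. The form $\alpha^{[p]}$ is overconvergent and is killed by $U$. Since $U$ is injective on $H^d_\rig(Y_k^\circ)$, we have $\alpha^{[p]}=dG$ for an overconvergent form $G$. Replacing $G$ by $G^{[p]}$, we may assume that $UG=0$. The operator $T$ fixes $\alpha^{[p]}$ and commutes with $d$ and $U$. So $TG$ is also a primitive of $\alpha^{[p]}$ killed by $U$. By Lemma \ref{value} and Proposition \ref{lambda}(ii),
\[
   e_0\CL_\alpha(0)=e_0\,\iota^*TG=\lambda(\alpha^{[p]}).
\]
By \eqref{depletion} and Proposition \ref{lambda}(i), the right-hand side equals
\[
   \lambda(\alpha)-q^{-d}\Fr\lambda(U\alpha)=\lambda(\alpha)-q^{-1}U^{-1}\lambda(U\alpha).
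\]
The last assertion of the theorem is Proposition \ref{lambda}(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro thm}]
Let $j(x)$ be the weight of $x\in\CU$, and put
\[
   L_p(\alpha,x):=\ell_x\bigl(\CL_\alpha(j(x))\bigr).
\]
This is analytic in $x$, since $\ell$ is a finite combination of elements of $\mathbf M$ with coefficients in $\CO(\CU)$. Part (a) follows from Theorem \ref{main}(a) and \eqref{gx}.

Since $\ell_{x_0}\circ\varepsilon$ is non-zero on $H^{d-1}_\dR(X_K)$, the number $\beta_{x_0}$ is an eigenvalue of $U$ on $N_0$. So $\ell_{x_0}=\ell_{x_0}\circ e_0$, and $1-U/(q\beta_{x_0})$ is invertible on $\CW$ by \eqref{bound}. Theorem \ref{main}(b) gives
\[
   L_p(\alpha,x_0)=\ell_{x_0}\lambda\Bigl(\Bigl(1-\frac U{q\beta_{x_0}}\Bigr)\alpha\Bigr).
\]
Take $\alpha=(1-U/(q\beta_{x_0}))^{-1}\omega$. Then the right-hand side is
\[
   \ell_{x_0}\lambda(\omega)=\ell_{x_0}S\lambda(\omega)=\pm(\log_\omega\Delta,\eta)=\pm\AJ_p(\Delta)(\eta\otimes\omega).\qedhere
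\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Classical weights that tend to $0$ in $\CD$ tend to $\infty$ as integers. So the operator $\lambda\mapsto\lambda-\pi^jq^{-1}U^{-1}\lambda U$ on $\Hom(\CW,eM\hotimes\BC_p)$ tends to the identity, and (i) follows from Theorem \ref{main}(a).

In (ii), both sides are non-zero by Theorem \ref{intro thm}. The assertions about $\Delta$ follow from $\AJ_p(\Delta)\neq0$. The function $L_p(\alpha,\cdot)$ does not vanish at $x_0$, so it has only finitely many zeros on the connected affinoid curve $\CU$. The last assertion now follows from Theorem \ref{intro thm}(a).
\end{proof}

\end{document}
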